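\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\a{\alpha}
\def\be{\beta}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title[Permutation networks]{On a permutation network with $\log_2 n!+o(n)$ switches.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A permutation network on $n$ wires is a fixed sequence of transpositions, or two-state switches, such that every permutation of the wires is the product of a subsequence. By counting, it has at least $\log_2 n!$ switches. The shortest networks known so far come from a construction of the 1960s, due to Goldstein and Leibholz and to Waksman, and for large $n$ they exceed this bound by between $0.44n$ and $0.53n$. We prove that $\log_2 n!+O\bigl(n(\log\log n)^6/\log n\bigr)$ switches suffice. So the minimum number of switches is $n\log_2 n-n\log_2 e+o(n)$, and Waksman's network is not optimal for any large $n$. Networks with $\log_2 n!+o(n)$ switches can be built, and set to realize a given permutation, in deterministic time $O(n\log n)$.
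\end{abstract}

\keywords{permutation networks, rearrangeability, matchings, random transpositions, asymptotics}
\subjclass[2020]{05A05, 05D40, 60B15, 68M10, 94C11}
\maketitle

\section{Introduction and main result}
A \emph{network} on $n$ wires is a sequence $\mathcal N=(\tau_1,\dots,\tau_m)$ of transpositions in $S_n$, called \emph{switches}; its size is $|\mathcal N|=m$. A \emph{state} $\omega\in\{0,1\}^m$ tells which switches are crossed, and it \emph{realizes} the permutation $\tau_1^{\omega_1}\cdots\tau_m^{\omega_m}$. Let $\Pi(\mathcal N)$ be the set of realized permutations. If $\Pi(\mathcal N)=S_n$, then $\mathcal N$ is called a \emph{permutation network}, or a rearrangeable network. It is a classical problem to find $P(n)$, the least size of a permutation network on $n$ wires. Throughout, $\log$ is the binary logarithm. Since there are $2^m$ states,
\begin{equation}\label{lower}
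P(n)\ge \log n!=n\log n-n\log e+O(\log n),\qquad \log e=1.4426\ldots
\end{equation}
For $n$ a power of $2$, the recursive network of Bene\v s \cite{Ben} has $n\log n-n/2$ switches. Goldstein and Leibholz \cite{GolLei} and Waksman \cite{Wak} independently lowered this to $n\log n-n+1$. Beauquier and Darrot \cite{BeaDar} extended their construction to all $n$:
\begin{equation}\label{waks}
P(n)\le\sum_{i=1}^n\lceil\log i\rceil=n\log n-c_nn+1,\qquad 0.913<c_n\le1 .
\end{equation}
We call these \emph{Waksman networks}; they have at most $n\log n$ switches. The recent paper of Groenland, Johnston, Radcliffe and Scott \cite{GJRS}, on networks that deliver $t\le n$ given inputs to arbitrary outputs, recounts the history and quotes the same two bounds. We know of no earlier improvement of the linear term in either of them.

Two related problems are known to have answers close to the counting bound. Babai and Erd\H os \cite{BabErd} proved that every finite group $G$ has a sequence of $\log|G|+\log\log|G|+O(1)$ elements whose subproducts cover $G$, but those elements are unrestricted. Munro, Raman, Raman and Rao \cite{MRRR} stored a permutation in $\log n!+o(n)$ bits by means of a truncated Bene\v s network, but its central blocks are coded directly and are not made of switches.

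We show that transpositions alone attain the bound \eqref{lower} up to $o(n)$. A \emph{layer} is a set of pairwise disjoint switches.

\begin{theorem}\label{main}
{\bf (1)} As $n\to\infty$,
\[
P(n)=\log n!+O\!\left(\frac{n(\log\log n)^6}{\log n}\right).
\]
{\bf (2)} A permutation network with $\log n!+o(n)$ switches, arranged in at most $(2+o(1))\log n$ layers, can be constructed in deterministic time $O(n\log n)$. A state of this network realizing any given permutation can be found in deterministic time $O(n\log n)$.
\end{theorem}

Time is counted in operations on words of $O(\log n)$ bits. The theorem is asymptotic: our networks beat \eqref{waks} only for extremely large $n$, and we do not claim that the remainder term is sharp.

The outer levels of the Bene\v s recursion are almost lossless, a fact also used in \cite{MRRR}. The linear excess in \eqref{waks} comes from the small subnetworks in the center. We stop the recursion early and fill the center with the following networks. Permutations act on the right and are multiplied from left to right, and $\Sym(I)$ is the group of permutations that move only points of $I$.

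\begin{theorem}\label{gadget}
Let $K$ be large and $\ell=\log\log K$. There exist a network $\mathcal G_K$ on $K$ wires and a set $I$ of $\Theta(K\ell^3/\log K)$ wires such that
\begin{gather}
|\mathcal G_K|\le\log K!+O(K\ell^6/\log K),\label{g1}\\
|\Pi(\mathcal G_K)|\ge\bigl(1-K^{-1/250}\bigr)K!,\label{g2}\\
\Pi(\mathcal G_K)\cdot\Sym(I)=S_K.\label{g3}
\end{gather}
\end{theorem}

Thus $\mathcal G_K$ realizes almost every permutation, and each of the others can be finished in a second round on the wires $I$. A Waksman network on $I$ has far more than $K$ switches, so we cannot afford one for each copy of $\mathcal G_K$. However, we can arrange that few copies need the second round, and Hall's theorem lets those few share one small network. Section 2 derives Theorem \ref{main} from Theorem \ref{gadget} in this way. Section 3 proves Theorem \ref{gadget}, using only Subsection \ref{ss:sparse} from Section 2.

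It helps to picture a token starting on each wire, with a crossed switch exchanging the two tokens on its wires. We allow fixed permutations to be inserted between switches at no cost. This does not change the problem: since $\{1,\tau\}\sigma=\sigma\{1,\sigma^{-1}\tau\sigma\}$, they can be moved to the front and then discarded, which affects neither rearrangeability nor \eqref{g1}--\eqref{g3}. Note also that inserting switches can only enlarge $\Pi(\mathcal N)$. All implied constants are absolute.

\section{Proof of Theorem \ref{main}.}
{\bf Part 1.} By \eqref{lower}, we need only the upper bound.

\subsection{Permutations that move few points.}\label{ss:sparse}
We first prove the following.

\smallskip
\noindent{\bf (S)} {\it Let $s\ge1$ and $M>31s$. There is a network on $M$ wires that realizes every permutation moving at most $s$ points. It is a concatenation, in some order, of at most $12\log^2(M/s)$ layers with at most $48M$ switches in total, and at most $3\log(M/s)$ Waksman networks on $31s$ wires.}
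\smallskip

We start with a concentrator, obtained by Pinsker's argument \cite{Pin}. For $a\ge30s$, join $2a$ left vertices to $a$ right vertices by three independent, uniformly random two-to-one maps. The resulting multigraph is a union of six matchings. If some set of at most $s$ left vertices cannot be matched into the right side, then by Hall's theorem some $k\le s$ left vertices have all their neighbors in a set of $k$ right vertices. One map sends a given $k$-set into a given $k$-set with probability $\binom{2k}{k}/\binom{2a}{k}\le(k/a)^k$. So the expected number of such pairs of sets is at most
\[
\sum_{k=1}^{s}\binom{2a}{k}\binom ak\left(\frac ka\right)^{3k}\le\sum_{k=1}^s\left(\frac{2e^2k}{a}\right)^k\le\sum_{k=1}^s2^{-k}<1 .
\]
Hence there is such a multigraph in which every set of at most $s$ left vertices can be matched. Deleting left vertices preserves this property.

Partition the wires into $A_{-1},A_0,\dots,A_J$, where $|A_{-1}|=s$, $|A_j|=30\cdot2^js$ for $0\le j<J$, and $1\le|A_J|\le30\cdot 2^Js$. Then $J\ge1$ and $2^J\le M/(15s)$. For $1\le j\le J$ take a multigraph as above with left side $A_j$ and right side $A_{j-1}$, and regard it as six layers of switches. Let \emph{sweep} $i$ consist of a Waksman network on $A_{-1}\cup A_0$, followed by these layers for $j=1,\dots,i$ in turn.

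Suppose that at most $s$ tokens are marked, and that they lie in $A_{-1}\cup\dots\cup A_i$. Then sweep $i$ can bring them all into $A_{-1}\cup\dots\cup A_{i-1}$. Indeed, the Waksman network clears $A_0$ of marked tokens. Once $A_{j-1}$ is clear, we clear $A_j$ by crossing just the switches of a matching from its marked tokens into $A_{j-1}$.

Let $\mathcal N$ consist of the sweeps $J,J-1,\dots,1$. Besides $J$ Waksman networks, it has $3J(J+1)\le6J^2$ layers, with at most $\sum_{i\le J}180\cdot2^is\le24M$ switches. If $x$ moves at most $s$ points, then some $c\in\Pi(\mathcal N)$ takes these points into $A_{-1}\cup A_0$. So $x=cwc^{-1}$ with $w\in\Sym(A_{-1}\cup A_0)$. Therefore (S) holds for $\mathcal N$, followed by a Waksman network on $A_{-1}\cup A_0$, followed by $\mathcal N$ in reverse order.

\subsection{The outer levels.}\label{ss:outer}
Recall the Bene\v s step. On $w$ wires let $\mathcal M$ be the layer $(1\,2),(3\,4),\dots$ of $\lfloor w/2\rfloor$ switches. Every $x\in S_w$ can be written as
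\begin{equation}\label{benes}
x=u\cdot(x_0,x_1)\cdot u',\qquad u,u'\in\Pi(\mathcal M),
\end{equation}
where $x_0\in S_{\lceil w/2\rceil}$ acts on the odd wires and $x_1\in S_{\lfloor w/2\rfloor}$ acts on the even wires, both listed in increasing order.

{\it Explanation.\/} Form a bipartite multigraph whose two sides are copies of the list of pairs $\{1,2\},\{3,4\},\dots$, including the singleton $\{w\}$ if $w$ is odd. Each token $v$ gives an edge from the pair containing $v$ to the pair containing $v^x$. If $w$ is odd, add a dummy edge between the singletons. The multigraph is a union of even cycles. Color their edges alternately ``odd'' and ``even'', with the dummy edge even. Let $u$ move each token to the wire of its color in its first pair. Let $u'$ move it from the wire of its color in its second pair to its destination.

Fix one factorization \eqref{benes} for each $w$ and $x$. If $w$ is even and $\mu$ is the product of all switches of $\mathcal M$, then also
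\begin{equation}\label{exchange}
x=(u\mu)\cdot(x_1,x_0)\cdot(\mu u').
\end{equation}

Apply the step recursively, starting from $n$ wires, to depth $h$. We get a binary tree with $N=2^h$ leaves. Leaf $i$ is a set of $K_i\in\{K,K+1\}$ wires, where $K=\lfloor n/N\rfloor$. There are $h$ layers before the leaves and $h$ after them, with at most $nh$ switches in all. Moreover,
\begin{equation}\label{account}
nh+\sum_i\log K_i!\le\log n!+N\log\bigl(e(K+2)\bigr).
\end{equation}
This holds because $N^n$ is the sum of $\binom{n+N-1}{N-1}\le(e(K+2))^N$ multinomial coefficients, of which $n!/\prod_iK_i!$ is the largest.

A leaf has an address in $\{0,1\}^h$. Its \emph{pattern} is obtained by writing a star in place of each digit that records a step down from a node of even size. The leaves with a given pattern form a \emph{class}. The children of an even node have equal sizes. Hence every way of filling in the stars gives a leaf of the class, and these leaves have equal sizes. An odd node has exactly one odd child, so a prefix of a pattern has at most three extensions by two more symbols. Consequently there are at most $3^{\lceil h/2\rceil}\le2N^{0.8}$ classes.

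Given $x\in S_n$, let $x_i$ be the permutation handed to leaf $i$ when \eqref{benes} is used at every node. Now use instead, at each even node, \eqref{benes} or \eqref{exchange} according to an independent fair coin. A coin only decides whether the two children exchange their permutations. So the same $N$ permutations $x_i$ are handed out, one to each leaf, and \emph{$x_i$ goes to a uniformly random leaf in the class of $i$}.

\subsection{The center.}
Take $h=\lfloor0.95\log n\rfloor$, so that $N=\Theta(n^{0.95})$ and $K=\Theta(n^{0.05})$. Put $p=K^{-1/250}$. On leaf $i$ place a fixed permutation $\sigma_i$ followed by $\mathcal G_{K_i}$, and let $I_i$ be the corresponding set from Theorem \ref{gadget}. Say that leaf $i$ \emph{fails} on $y\in S_{K_i}$ if $y\notin\sigma_i\Pi(\mathcal G_{K_i})$.

Choose the $\sigma_i$ independently and uniformly. For a class $C$ and a permutation $y$ of the appropriate size, let $Z$ be the number of leaves in $C$ that fail on $y$. By \eqref{g2}, $\E\,2^Z\le(1+p)^{|C|}\le2^{2p|C|}$, so
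\[
\Prob\bigl(Z>2p|C|+K^2\bigr)\le2^{-K^2}.
\]
There are at most $N(K+1)!<2^{K^2}$ pairs $(C,y)$. Hence we can fix the $\sigma_i$ so that $Z\le2p|C|+K^2$ for all of them.

Let $x\in S_n$ be arbitrary, and toss the coins of Subsection \ref{ss:outer}. The expected number of leaves that fail on the permutation handed to them is at most
\[
\sum_C\sum_{i\in C}\frac{2p|C|+K^2}{|C|}\le2pN+2K^2N^{0.8}\le3pN
\]
for large $n$. Choose an outcome with at most $3pN$ failures. By \eqref{g3}, the permutation handed to leaf $i$ equals $g_if_i$, with $g_i\in\sigma_i\Pi(\mathcal G_{K_i})$ and $f_i\in\Sym(I_i)$. We take $f_i=1$ unless the leaf fails. Then $\prod_if_i$ is a permutation of $\bigcup_iI_i$ that moves at most
\[
3pN(K+1)\le s:=\lceil n/\log^3n\rceil
\]
points.

So place one network (S) on $\bigcup_iI_i$, after the leaf networks and before the last $h$ layers. The whole network does not depend on $x$, and it realizes $x$. The network (S) has $M=\Theta\bigl(n(\log\log n)^3/\log n\bigr)$ wires and size $O(M+s\log^2n)=O(M)$. By \eqref{g1} and \eqref{account},
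\[
P(n)\le nh+\sum_i|\mathcal G_{K_i}|+O(M)\le\log n!+O\!\left(\frac{n(\log\log n)^6}{\log n}\right).
\]
\qed

\medskip
{\bf Part 2.} Use Subsection \ref{ss:outer} with $h=\lfloor\log n-\log\log\log n\rfloor$, so that $K=\Theta(\log\log n)$. By exhaustive search find shortest permutation networks on $K$ and $K+1$ wires, and tabulate a state for every permutation. By \eqref{waks} this takes time $2^{O(K\log^2K)}=n^{o(1)}$. Put these networks on the leaves. By Part 1 and \eqref{account}, the total size is at most
\[
nh+\sum_i\bigl(\log K_i!+o(K)\bigr)\le\log n!+o(n).
\]
The number of layers is at most $2h+O(K\log K)=(2+o(1))\log n$. To realize a permutation, compute the factorizations \eqref{benes} by following the cycles, in time $O(n)$ per level, and then consult the tables. \qed

\section{Proof of Theorem \ref{gadget}.}
The network will be a concatenation
\[
\mathcal G_K=\mathcal S\,(\tau_1,\dots,\tau_m),\qquad\mathcal S=\mathcal C^+\,\mathcal T\sigma\mathcal A ,
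\]
where the $\tau_i$ are random transpositions. We will prove \eqref{g2} by a second moment computation in the Fourier basis. The part $\mathcal T\sigma\mathcal A$ controls the representations of small dimension. The part $\mathcal C^+$ turns ``almost every permutation'' into ``every permutation'' in \eqref{g3}. It has more switches than \eqref{g1} allows us to waste, so we must also show that nearly every switch of $\mathcal S$ contributes a full bit of entropy.

There are two kinds of randomness below: in the \emph{design} of the network, and in its \emph{state}. The entropy $H$ (in bits) and the quantities $F_k$ defined next always refer to a random state of a fixed design.

For a random permutation $x$ with an independent copy $x'$, let
\[
F_k(x)=\sum_u\Prob\bigl(u^x=u^{x'}\bigr),\qquad F_0=1,
\]
where $u$ runs over the ordered $k$-tuples of distinct points. This is the squared Hilbert--Schmidt norm of the transition matrix of $x$ on such tuples. Doubly stochastic matrices have operator norm $1$, so multiplying $x$ by an independent random permutation does not increase $F_k$. Conditioning $x$ on an event of probability at least $1/2$ multiplies $F_k$ by at most $4$. For uniform $x$ we have $F_k=1$.

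\subsection{Butterflies.}
The \emph{butterfly} on an interval of $Q=2^b$ wires consists of the layer that pairs $v$ with $v+Q/2$, followed by butterflies on the two halves. It has $b$ layers and $Qb/2$ switches. There is exactly one route from each input to each output, so different states realize different permutations. Two tokens meet at a switch at most once. Let $\mathcal B$ be the set of realized permutations, and let $a$ be uniform on $\mathcal B$. We claim that for large $Q$
\begin{equation}\label{bfF}
F_k(a)\le k^{k/2}\quad(k\le Q),\qquad F_k(a)\le\exp(30b^2k^2/Q)\quad(k\le Q^{5/8}).
\end{equation}

Given $a$, join two tokens if they meet. This defines a $b$-regular graph. Let $\gamma(S)$ be the number of its edges inside a set $S$ of $s$ tokens. Then
\[
\gamma(S)\le\tfrac12s\log s .
\]
This follows by induction on $b$. If the first layer sends $s_0$ and $s_1$ tokens of $S$ to the two halves, then it contributes at most $\min(s_0,s_1)\le\frac12(s\log s-s_0\log s_0-s_1\log s_1)$ edges, by concavity of the binary entropy function.

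The tokens of a $k$-tuple $u$ visit $kb-\gamma(u)$ switches, and $u^a=u^{a'}$ exactly when the two states agree on these switches. Hence
\[
F_k(a)=Q^{-k}\,\E\sum_u2^{\gamma(u)},
\]
which gives the first bound in \eqref{bfF}. For the second, group the tuples $u$ by the set $S$ of non-isolated vertices in the graph they induce. At most $k^{|S|}Q^{k-|S|}$ tuples have a given $S$, and $S$ splits into connected components of sizes between $2$ and $k$. A $b$-regular graph on $Q$ vertices has at most $Q(eb)^s$ connected sets of size $s$. With $\eta=ebk/Q$ we obtain
\[
Q^{-k}\sum_u2^{\gamma(u)}\le\prod_{\substack{C\text{ connected}\\2\le|C|\le k}}\!\!\Bigl(1+(k/Q)^{|C|}2^{\gamma(C)}\Bigr)\le\exp\Bigl(Q\sum_{s=2}^k(\eta\sqrt s\,)^s\Bigr).
\]
The ratio of consecutive terms in the last sum is at most $\eta\sqrt{ek}\le1/2$. So the sum is at most $4\eta^2$, and \eqref{bfF} follows.

Next, fix $a\in\mathcal B$, and let $\Gamma$ be a conjugacy class of $S_Q$ whose elements move $s$ points. We claim that
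\begin{equation}\label{bfclass}
|\{g\in\Gamma:\ ga\in\mathcal B\}|\le24^Q\,Q^{-s/24}\,|\Gamma| .
\end{equation}
Suppose the elements of $\Gamma$ have $c_i$ cycles of length $i$, and $s'$ points on cycles of length at least $3$. Then $c:=\sum_{i\ge2}c_i\le s/2-s'/6$. Writing $(Q)_s$ for the falling factorial, we have
\begin{equation}\label{classsize}
|\Gamma|=\frac{(Q)_s}{\prod_{i\ge2}i^{c_i}c_i!}\ge\frac{(Q/e)^s}{2^sQ^c}\ge6^{-Q}Q^{s/2+s'/6}.
\end{equation}
Let $g\in\Gamma$ with $ga\in\mathcal B$, and let $S$ be the set moved by $g$. Tokens outside $S$ have the same routes under $ga$ as under $a$. Thus $S$ determines the state of $ga$ except at the \emph{inner} switches, those visited by no token outside $S$. There are at most $sb/2$ of these. So the left side of \eqref{bfclass} is at most $2^QQ^{s/2}$. By \eqref{classsize}, this suffices if $s'\ge s/4$.

Let $s'<s/4$. Form a set $U\subseteq S$ from the $s'$ points on long cycles of $g$ and one random point of each $2$-cycle. The restriction of $g$ to $U$ determines $g$. Consider the routes under $ga$. At most $s'b$ inner switches are visited by a token from a long cycle, and at most $s/2$ are visited by both tokens of a $2$-cycle. Every other inner switch is visited by $U$ with probability $3/4$. So for some choice of $U$ the number of inner switches it visits is at most
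\[
\frac34\cdot\frac{sb}2+\frac14\Bigl(s'b+\frac s2\Bigr)\le\frac{7sb}{16}+\frac s8 .
\]
Now $g$ can be recovered from $(S,U)$ and a string of $\lfloor 7sb/16+s/8\rfloor$ bits: trace the tokens of $U$ one at a time, and read the next bit on reaching an inner switch for the first time. Therefore the left side of \eqref{bfclass} is at most $3^Q2^{Q/8}Q^{7s/16}\le4^QQ^{7s/16}$. Together with \eqref{classsize}, this proves \eqref{bfclass}.

\subsection{The part $\mathcal T\sigma\mathcal A$.}
We need a substitute for the butterfly when $K$ is not a power of $2$. Choose powers of two $Q=2^b$ and $B$ with
\[
K/\log^2K\le Q<2K/\log^2K,\qquad K^{0.2}\le B<2K^{0.2}.
\]
Put $q=\lfloor K/Q\rfloor-1$, $Q_1=\dots=Q_q=Q$, $Q_0=K-qQ\in[Q,2Q)$, and $\theta_i=Q_i/K$. Both $q+1$ and $1/\theta_i$ are at most $\log^2K$.

Cut the wires into \emph{blocks} of length $B$, with at most one short block left over. A real matrix with integer row and column sums can be rounded, entry by entry, up or down, without changing these sums \cite{Bar}. So we can color the wires with $0,\dots,q$ in such a way that the set $V_i$ of wires of color $i$ has size $Q_i$, and meets each full block in $\lfloor\theta_iB\rfloor$ or $\lceil\theta_iB\rceil$ wires. Within each block, let each color occupy an interval.

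To define $\mathcal T$, put a butterfly on each full block. Then delete every sub-butterfly that starts after layer $\lceil3\ell\rceil$ and has all its wires of one color. At each depth at most $q$ sub-butterflies of a block have more than one color. Hence $\mathcal T$ has at most
\begin{equation}\label{deep}
qK2^{-3\ell}\le K/\log K
\end{equation}
switches after layer $\lceil3\ell\rceil$. Let $t$ be the permutation realized by a uniformly random state of $\mathcal T$. The deletions do not affect the color of the wire on which a token ends. So a token from a full block ends in $V_i$ with probability within $1/B$ of $\theta_i$.

Let $\sigma$ be uniform on $\prod_i\Sym(V_i)$; it is part of the design. Let $\mathcal A$ consist of a Waksman network on $V_0$ and butterflies on $V_1,\dots,V_q$. From now on $a=(a_0,\dots,a_q)$ has independent components, with $a_0$ uniform on $\Sym(V_0)$ and the others given by uniformly random states of the butterflies.

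For a word $w\in\{0,\dots,q\}^k$, let $k_i$ be the number of letters $i$ in it; we consider only words with all $k_i\le Q_i$. For every $\sigma$ we have $F_k(t\sigma a)\le F_k(a)=\sum_w\prod_iF_{k_i}(a_i)$. By \eqref{bfF}, it follows that
\begin{equation}\label{Fcrude}
F_k(t\sigma a)\le
\begin{cases}
(2\log^2K)^k,&k\le K^{0.6},\\
(\log^2K)^k\,k^{k/2},&k\le K.
\end{cases}
\end{equation}
For one value of $k$ we need a much sharper bound:
\begin{equation}\label{Fsharp}
\E_\sigma F_{k}(t\sigma a)\le1+o(1),\qquad k=k_*:=\lceil K^{0.3}\rceil .
\end{equation}
Let $P_u(w)$ be the probability that the tuple $u^t$ has color word $w$. Then
\begin{equation}\label{Favg}
\begin{aligned}
\E_\sigma F_k(t\sigma a)&\le\sum_u\sum_wP_u(w)^2\prod_i\frac{F_{k_i}(a_i)}{(Q_i)_{k_i}}\\
&\le(1+o(1))\,K^{-k}\sum_u\sum_w\frac{P_u(w)^2}{\theta_{w_1}\cdots\theta_{w_k}} .
\end{aligned}
\end{equation}

{\it Explanation.\/} Let $\phi(v)$ be the distribution of $v^a$, viewed as a vector. Given $u^t=v$ and $u^{t'}=v'$, the two copies agree on $u$ with probability $\langle\phi(v^\sigma),\phi((v')^\sigma)\rangle$. This is zero unless $v$ and $v'$ have the same color word $w$, and it is at most the mean of the two squared norms. Each of $v^\sigma$, $(v')^\sigma$ is uniform among the tuples with word $w$, so the expected squared norm is the product in the first line. The second line uses \eqref{bfF} and $b^2k^2/Q\to0$.

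The blocks are permuted independently by $t$, so the last sum over $w$ in \eqref{Favg} is a product over blocks. A full block containing exactly one entry of $u$, with color probabilities $p_i$, contributes
\[
\sum_i\frac{p_i^2}{\theta_i}=1+\sum_i\frac{(p_i-\theta_i)^2}{\theta_i}\le1+\frac{\log^4K}{B^2}.
\]
Any block containing $j$ entries contributes at most $(\log^2K)^j$. Let $Z(u)$ count the entries that lie in the short block or share a block with another entry. If $k$ entries are drawn independently and uniformly, each draw increases $Z$ with conditional probability at most $kB/K$, and by at most $2$. So the right side of \eqref{Favg} is at most
\[
(1+o(1))\Bigl(1+\frac{\log^4K}{B^2}\Bigr)^k\Bigl(1+\frac{kB\log^4K}{K}\Bigr)^k=1+o(1).
\]
This proves \eqref{Fsharp}.

\subsection{The part $\mathcal C^+$.}
Let $r=\lceil6\ell\rceil$, and let $\pi_1,\dots,\pi_r$ be independent and uniform in $S_K$. Every permutation is a product of two involutions, so there is a two-layer network that realizes both $1$ and $\pi_i$. Let $\mathcal C$ consist of these networks for $i=r,\dots,1$, followed by the network (S) with $M=K$ and $s=\lceil K/\log^2K\rceil$. We claim that for every fixed $X\subseteq S_K$ with $|X|\ge K!/2$,
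\begin{equation}\label{cover}
\Prob\bigl(\Pi(\mathcal C)X\ne S_K\bigr)\le r/K .
\end{equation}

We first use Maurey's concentration argument \cite{Mau}. Let $f(x)$ be the Hamming distance from a uniform $x\in S_K$ to $X$. A transposition changes $f$ by at most $2$, so exposing the values of $x$ one by one gives a martingale with differences at most $2$ in absolute value. By Azuma's inequality, each of the events $\pm(f-\E f)\ge u$ has probability at most $e^{-u^2/(8K)}$. Since $\Prob(f=0)\ge1/2$, we get $\E f\le3\sqrt K$. Hence the complement of $Y_0=\{x:f(x)\le s\}$ has density $p_0$ satisfying
\[
Kp_0\le\exp\bigl(-K/(10\log^4K)\bigr).
\]

Next we use the squaring argument of \cite{BabErd}. Let $Y_i=\{1,\pi_i\}Y_{i-1}$, and let $p_i$ be the density of its complement. Given $Y_{i-1}$, the expectation of $p_i$ is $p_{i-1}^2$. By Markov's inequality, with probability at least $1-r/K$ we have $Kp_i\le(Kp_{i-1})^2$ for all $i\le r$. In that case $p_r\le\exp(-K\log^2K/10)<1/K!$, so $Y_r=S_K$. By (S), $Y_r\subseteq\Pi(\mathcal C)X$, and \eqref{cover} follows.

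The network $\mathcal C$ consists of $D=O(\ell^2)$ layers, and of Waksman networks with $O(K\ell/\log K)$ switches in total. Immediately after each of the $D$ layers insert a \emph{batch} of $R=\lceil2\ell\rceil$ \emph{new} layers. Each new layer is an independent, uniformly random matching with $\lfloor K/2\rfloor$ edges. The result is $\mathcal C^+$. The design of $\mathcal S=\mathcal C^+\mathcal T\sigma\mathcal A$ consists of the $\pi_i$, the new layers and $\sigma$, all independent.

\subsection{The entropy of $\mathcal S$.}
Let $\mathcal L$ be $\mathcal C^+$ with its Waksman networks removed, followed by the first $\lceil3\ell\rceil$ layers of $\mathcal T$. It has $L=O(\ell^3)$ layers. By \eqref{deep} and $Q_0<2Q$,
\begin{equation}\label{sizeS}
|\mathcal S|=|\mathcal L|+\tfrac12qQb+O(K\ell/\log K)\le\tfrac12K\log K+O(K\ell^3).
\end{equation}
Let $y$ and $z$ be realized by uniformly random states of $\mathcal L$ and of the remaining layers of $\mathcal T$, with $y,z,a$ independent. Put
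\[
x=yz\sigma a\in\Pi(\mathcal S),\qquad\Delta=|\mathcal S|-H(x)\ge0 .
\]
We will show in two steps that, on average over the design,
\begin{equation}\label{Delta}
\E\Delta=O(K\ell^3/\log K).
\end{equation}

{\bf (1)} Let $\mu_j$ be the product of the switches in layer $j$ of $\mathcal L$. A starting wire $v$ and a vector $\eps\in\{0,1\}^L$ define a \emph{route}, namely the sequence of wires obtained by applying $\mu_1^{\eps_1},\dots,\mu_L^{\eps_L}$ to $v$ in turn. In a uniformly random state, the route of token $v$ is distributed as the route defined by a uniform $\eps$. Call a route \emph{ambiguous} if a different route has the same two ends. The routes of all tokens determine the state, and ambiguity is determined by the ends. Therefore
\begin{equation}\label{amb}
|\mathcal L|-H(y)\le\sum_vH(\text{route of }v\mid v^y)\le L\sum_v\Prob(\text{route of $v$ is ambiguous}).
\end{equation}

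Fix the $\pi_i$, a wire $v$, a vector $\eps$ with a $1$ in every batch, and any vector $\eps'$. We show that, over the choice of the new layers, the two routes are different and end on the same wire with probability at most $2/(K-3)$.

Suppose first that $\eps$ and $\eps'$ differ at a new layer $j$. Condition on all other layers. The routes end together only if $\mu_j$ takes a specified wire to a specified wire. This has probability at most $1/(K-1)$.

Suppose now that they agree at all new layers. If the routes first separate in $\mathcal T$, then they end apart, by uniqueness of routes in a butterfly. Otherwise they first separate at one of the $D$ layers of $\mathcal C$. These $D$ events are disjoint. Consider one of them, and let $j$ be the first layer of the following batch with $\eps_j=1$. The event does not depend on $\mu_j$, and on it the routes reach layer $j$ on distinct wires $u,u'$. Given all other layers, they end together only if $(u')^{\mu_j}=\psi(u^{\mu_j})$ for a specified bijection $\psi$. We have $u^{\mu_j}=u'$ with probability at most $1/(K-1)$. Given any other value of $u^{\mu_j}$, each value of $(u')^{\mu_j}$ has probability at most $1/(K-3)$. This proves the bound $2/(K-3)$.

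A uniform $\eps$ vanishes on some batch with probability at most $D2^{-R}$. Summing over $\eps'$ and using \eqref{amb}, we get
\begin{equation}\label{ent1}
\E\bigl[|\mathcal L|-H(y)\bigr]\le KL\Bigl(D2^{-R}+\frac{2^{L+1}}{K-3}\Bigr)=O\Bigl(\frac{K\ell^5}{\log^2K}\Bigr).
\end{equation}

{\bf (2)} Since $x,y,z$ determine $a$, the chain rule gives
\begin{equation}\label{chain}
H(x)\ge H(x\mid z,a_0)=H(y)+\tfrac12qQb-H(y\mid x,z,a_0).
\end{equation}
Let $W$ be the number of $y'\in\Pi(\mathcal L)$ such that $x=y'z\sigma a'$ for some $a'\in\Pi(\mathcal A)$ with $a'_0=a_0$. The last entropy in \eqref{chain} is at most the expectation of $\log W$.

Fix $\mathcal L,y,z,a$, leaving only $\sigma$ random. Each token has at most $2^L$ possible destinations in $\mathcal L$. So at most $\binom Ks2^{Ls}$ elements $y'\in\Pi(\mathcal L)$ differ from $y$ at exactly $s$ points. For such a $y'$, the permutation $g=z^{-1}(y')^{-1}yz$ moves $s$ points, and we need $a'=\sigma^{-1}g\sigma a$. This is impossible unless $g$ preserves every $V_i$ and fixes $V_0$ pointwise. In that case the restrictions of $\sigma^{-1}g\sigma$ to $V_1,\dots,V_q$ are independent and uniform in their conjugacy classes. By \eqref{bfclass},
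\[
\E_\sigma W\le\sum_{s=0}^K\binom Ks2^{Ls}\min\bigl\{1,\,24^KQ^{-s/24}\bigr\}.
\]
Let $s_0=\lceil150K/\log K\rceil$. For large $K$ we have $2^LQ^{-1/24}\le K^{-1/25}$, so the terms with $s>s_0$ add up to at most $48^K2^{-6K}<1$. The other terms add up to at most $(eK2^L/s_0)^{s_0}=2^{O(K\ell^3/\log K)}$. By Jensen's inequality,
\[
\E_\sigma H(y\mid x,z,a_0)=O(K\ell^3/\log K).
\]
Together with \eqref{sizeS}, \eqref{ent1} and \eqref{chain}, this proves \eqref{Delta}.

\medskip
Call the design \emph{good} if $F_{k_*}(t\sigma a)\le10$ and $\Delta\le10\,\E\Delta$. By \eqref{Fsharp} and Markov's inequality, it is good with probability at least $3/4$.

Fix a good design. Let $p(\cdot)$ be the distribution of $x$, and $Y=\log\bigl(2^{|\mathcal S|}p(x)\bigr)$. Averaging over $x$, we have $\E Y=\Delta$ and $\E\max(-Y,0)\le\E\,2^{-Y}\le1$. So $\E\max(Y,0)\le\Delta+1$, and $Y\le2\Delta+2$ with probability at least $1/2$. Let $\nu_1$ be the distribution of $x$ conditioned on this event. It is supported in $\Pi(\mathcal S)$, and
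\begin{equation}\label{maxnu}
\max\nu_1\le2^{-|\mathcal S|+2\Delta+3}=2^{-|\mathcal S|+O(K\ell^3/\log K)} .
\end{equation}
Let $\nu_0$ be the distribution of $t\sigma a$. Observe that $x$ is $t\sigma a$ multiplied on the left by an independent permutation. So, by \eqref{Fcrude}, both $\nu_0$ and $\nu_1$ satisfy
\begin{equation}\label{F}
F_{k_*}\le40,\qquad F_k\le
\begin{cases}
(\log K)^{3k},&1\le k\le K^{0.6},\\
(\log K)^{3k}k^{k/2},&1\le k\le K.
\end{cases}
\end{equation}
For $\nu_0$ this needs only the condition $F_{k_*}(t\sigma a)\le10$, which depends on $\sigma$ alone.

\subsection{The random switches.}
By \eqref{sizeS}, we can fix a constant $C_0\ge1$ such that, for every design,
\[
\log K!-|\mathcal S|\ge m_0:=\bigl\lceil\tfrac12K\log K-\Lambda K\bigr\rceil,\qquad\Lambda:=C_0\ell^3 .
\]
Put $\delta=1000\Lambda/\log K$, and let $I$ be any set of $\lceil\delta K\rceil$ wires. Let $\tau_1,\tau_2,\dots$ be independent uniform transpositions, independent of the design of $\mathcal S$.

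We follow the method of Diaconis and Shahshahani \cite{DiaSha}; the facts about representations used here are in \cite{Dia} and \cite{Sag}. For a partition $\la$ of $K$, let $\rho_\la$ be the irreducible unitary representation of $S_K$, and $d_\la$ its dimension, which is the number of standard tableaux of shape $\la$. For a distribution $\nu$ on $S_K$, put $\hat\nu(\la)=\sum_g\nu(g)\rho_\la(g)$ and $w_\la(\nu)=\|\hat\nu(\la)\|_{\rm HS}^2$. Plancherel's formula states that
\begin{equation}\label{planch}
\sum_\la d_\la w_\la(\nu)=K!\sum_g\nu(g)^2 .
\end{equation}
It implies
\begin{equation}\label{miss}
1-\frac{|\operatorname{supp}\nu|}{K!}\le\frac1{K!}\sum_g\bigl(K!\,\nu(g)-1\bigr)^2=\sum_{\la\ne(K)}d_\la w_\la(\nu).
\end{equation}

The matrix $\frac12(1+\rho_\la(\tau_i))$ is an orthogonal projection. By Schur's lemma its expectation is a scalar $\be_\la\in[0,1]$. By Frobenius' formula for the character of a transposition,
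\begin{equation}\label{beta}
\be_\la=\frac12\Bigl(1+\sum_i\frac{\la_i(\la_i-2i+1)}{K(K-1)}\Bigr)\le\frac12\Bigl(1+\sum_i\frac{\la_i^2}{K^2}\Bigr).
\end{equation}
Given the $\tau_i$, let $\nu^{(m)}$ be the distribution of $g\tau_1^{\omega_1}\cdots\tau_m^{\omega_m}$, where $g$ has distribution $\nu$ and $\omega$ is independent and uniform. Averaging over $\tau_m,\dots,\tau_1$ in this order, we obtain
\begin{equation}\label{decay}
\E\,w_\la(\nu^{(m)})=\be_\la^m\,w_\la(\nu).
\end{equation}

Call a row of $\la$ \emph{long} if it has at least $K/\log^2K$ cells, and let $\a(\la)K$ be the total number of cells in long rows. We claim that, if $\nu$ satisfies \eqref{F} and $m\ge m_0$, then
\begin{equation}\label{low}
\sum_{\la\ne(K),\ \a(\la)\ge\delta}d_\la w_\la(\nu)\be_\la^m=O(K^{-0.01}).
\end{equation}
The link with \eqref{F} is as follows. Let $S_K$ act on a finite set $\Omega$, and let $g,g'$ be independent with distribution $\nu$. Computing the Hilbert--Schmidt norm of the transition matrix on $\Omega$ in two bases gives
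\begin{equation}\label{mult}
\sum_{u\in\Omega}\Prob\bigl(u^g=u^{g'}\bigr)=\sum_\la\bigl(\text{multiplicity of $\rho_\la$ in }\mathbb C^\Omega\bigr)\,w_\la(\nu).
\end{equation}

{\bf Case $\la_1\ge0.99K$.} Write $\la=(K-j,\bar\la)$, where $1\le j\le K/100$. By \eqref{beta}, $\be_\la\le1-\frac jK\bigl(1-\frac jK\bigr)\le e^{-0.99j/K}$. Since $0.99/(2\ln2)>0.714$, for large $K$ we have
\[
\be_\la^m\le K^{-0.71j}.
\]
Also $d_\la\le\binom Kjd_{\bar\la}$. By the branching rule, the multiplicity of $\rho_\la$ in the action on $k$-tuples is the number of standard tableaux of the skew shape $\la/(K-k)$. For $j\le k\le K/2$ this shape consists of $\bar\la$ and a separate row of $k-j$ cells, so the number is $\binom kjd_{\bar\la}$. Thus, by \eqref{mult},
\[
T_j:=\sum_{\la_1=K-j}d_\la w_\la(\nu)\be_\la^m\le K^{-0.71j}\,\frac{\binom Kj}{\binom kj}\,F_k\le\Bigl(\frac{eK^{0.29}}{k}\Bigr)^jF_k .
\]
For $j\le k_*$ take $k=k_*$, which gives $T_j\le40(eK^{-0.01})^j$. For $j>k_*$ take $k=j$. Use the first case of \eqref{F} if $j\le K^{0.6}$, and the second case otherwise. Both give $T_j\le(eK^{-0.01}\log^3K)^j$. Hence $\sum_jT_j=O(K^{-0.01})$.

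{\bf Case $\la_1<0.99K$ and $\a=\a(\la)\ge\delta$.} Let $\kappa\le\log^2K$ be the number of long rows. The other rows form a partition $\la^*$ of $k=(1-\a)K$. Let $\Omega$ be the set of ordered partitions of the wires into sets of sizes $\la_1,\dots,\la_\kappa$ and $k$ singletons. Then
\[
d_\la w_\la(\nu)\le(\kappa+1)^Kd_{\la^*}w_\la(\nu)\le(\kappa+1)^K\kappa^KF_k\le2^{O(K\ell)}K^{(1-\a)K/2}.
\]

{\it Explanation.\/} A standard tableau of shape $\la$ is determined by the sets of entries in the long rows and the relative order of the remaining entries. This gives the first inequality. By Young's rule, the multiplicity of $\rho_\la$ in $\mathbb C^\Omega$ is the number of semistandard tableaux of shape $\la$ and content $(\la_1,\dots,\la_\kappa,1^k)$. Filling each long row with its own index shows that there are at least $d_{\la^*}$ of them. The left side of \eqref{mult} is at most $\kappa^KF_k$, since at most $\kappa^K$ elements of $\Omega$ have a given tuple of singletons. This gives the second inequality, and \eqref{F} gives the third.

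Put $\a'=\min(\a,0.99)$. By \eqref{beta}, $\be_\la\le\frac12(1+\a\a'+\log^{-2}K)$, and this bound lies in $[1/2,1]$. Since $m\ge m_0$, it follows that
\[
d_\la w_\la(\nu)\be_\la^m\le K^{-\frac K2(\a-\log(1+\a\a'))}\,2^{\Lambda K+O(K\ell)}.
\]
The function $\a-\log(1+\a\a')$ vanishes at $0$, is concave on $[0,0.99]$, exceeds $0.004$ at $0.99$, and increases on $[0.99,1]$. So it is at least $\a/250\ge\delta/250$. By the choice of $\delta$, each term in this case is at most $2^{-\Lambda K+O(K\ell)}$. There are at most $2^K$ partitions of $K$, and \eqref{low} follows.

\subsection{Choice of the network.}
Let
\[
m=\bigl\lceil\log K!+C_1K\ell^6/\log K\bigr\rceil-|\mathcal S|,\qquad\mathcal G_K=\mathcal S\,(\tau_1,\dots,\tau_m),
\]
where $C_1$ is a large constant. Then \eqref{g1} holds, and $m_0\le m\le K\log K$ for large $K$.

Fix a good design. If $\a(\la)<\delta$, then $\sum_i\la_i^2/K^2\le\delta^2+\log^{-2}K\le2\delta^2$. By \eqref{beta}, \eqref{planch} and \eqref{maxnu},
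\begin{align*}
\sum_{\a(\la)<\delta}d_\la w_\la(\nu_1)\be_\la^m&\le K!\,(\max\nu_1)\,2^{-m}e^{2\delta^2m}\\
&\le K!\,2^{-|\mathcal S|-m+O(K\ell^6/\log K)}\le K^{-1},
\end{align*}
provided $C_1$ is large enough; the implied constant here does not depend on $C_1$. The distribution $\nu_1^{(m)}$ is supported in $\Pi(\mathcal G_K)$. So \eqref{miss}, \eqref{decay} and \eqref{low} show that the expected fraction of $S_K$ outside $\Pi(\mathcal G_K)$ is $O(K^{-0.01})$. By Markov's inequality, \eqref{g2} holds with conditional probability $1-o(1)$.

It remains to obtain \eqref{g3}. Consider the set
\[
X=\Pi(\mathcal T\sigma\mathcal A)\cdot\Pi(\tau_1,\dots,\tau_{m_0})\cdot\Sym(I).
\]
It contains the support of the convolution of $\nu_0^{(m_0)}$ with the uniform distribution on $\Sym(I)$. The Fourier transform of the latter is the orthogonal projection onto the $\Sym(I)$-invariant vectors. By the branching rule, it vanishes unless $\la_1\ge|I|$, and then $\a(\la)\ge\delta$. Thus only the partitions in \eqref{low} contribute to \eqref{miss} for this convolution. Consequently, for every $\sigma$ with $F_{k_*}(t\sigma a)\le10$, we have $|X|\ge K!/2$ with conditional probability $1-o(1)$.

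The set $X$ depends only on $\sigma$ and $\tau_1,\dots,\tau_{m_0}$, so it is independent of $\pi_1,\dots,\pi_r$. By \eqref{cover}, the probability that $|X|\ge K!/2$ and yet $\Pi(\mathcal C)X\ne S_K$ is $o(1)$. Finally,
\[
\Pi(\mathcal C)X\subseteq\Pi(\mathcal G_K)\Sym(I),
\]
since we may leave the new layers and the switches $\tau_i$, $i>m_0$, uncrossed. So \eqref{g1}--\eqref{g3} hold simultaneously with probability at least $3/4-o(1)$, and a network with these properties exists. \qed

\end{document}
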